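\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thmm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ind}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\LT}{\mathcal T}
\newcommand{\LC}{\mathcal C}
\newcommand{\LM}{\mathcal M}
\newcommand{\LF}{\mathcal F}
\newcommand{\LK}{\mathcal K}
\newcommand{\hol}{\mathsf{hol}}
\newcommand{\Triv}{\operatorname{Triv}}
\newcommand{\Piv}{\operatorname{Piv}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\enc}{\operatorname{enc}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\lr}{\leftrightarrow}
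\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\sq}{\rightsquigarrow}
\newcommand{\tp}{\tilde\phi}

\title[Topological conditioning for arbitrary gauge groups]{Topological conditioning of the metric graph Gaussian free field for arbitrary gauge groups, and intensity doubling down to dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lupu computed the probability that all sign clusters of the metric graph Gaussian free field are trivial for a $\{-1,1\}$-valued gauge field, and described the field conditioned on this event. We extend both statements to gauge fields with values in any group. The two identities become inequalities, governed by one non-negative defect, which vanishes exactly when the holonomy groups have at most two elements. For larger holonomy groups on domains of $\R^d$, the defect disappears in the scaling limit if and only if $d\geq 6$.

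We deduce that the macroscopic cycles of the sign clusters converge to a Brownian loop soup of doubled intensity for all $d\geq 6$. Lupu and Werner had proved this for $d\geq 7$. For $d>8$ we show that the clusters carrying these cycles converge to Brownian loops decorated with Brownian snakes. This completes the proof of the intensity doubling conjecture in its original form.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the cycles contained in the sign clusters of the metric graph Gaussian free field (GFF), and with the effect of forbidding some of them.

Let $\mathcal G=(V,E)$ be a finite electrical network without self-loops or multiple edges, with conductances $C(x,y)$, and set $W(x)=\sum_{y}C(x,y)$. We write $V=V_{\rm int}\sqcup V_\partial$ and assume that each vertex can be joined to the boundary $V_\partial$. Let $\tp$ be the GFF on the associated metric graph, equal to $0$ on $V_\partial$. Let $\LL^\alpha$ be the metric graph loop soup of intensity $\alpha\mu^{\rm loop}$. The occupation field $\ell(\LL^{1/2})$ is distributed as $\tp^2/2$ \cite{LJ11,Lup16}.

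Let $\Gamma$ be any group. A \emph{gauge field} assigns to each oriented edge an element $U(x,y)=U(y,x)^{-1}$ of $\Gamma$. The \emph{holonomy} $\hol(\wp)$ of a path is the ordered product of these elements along it. A loop is \emph{trivial} if its holonomy is $1$, and a cluster is trivial if all closed paths in it are. Let $\{\tp\in\LT_U\}$ be the event that all sign clusters are trivial, and set
\[
m_U=\mu^{\rm loop}(\hol\neq 1),\qquad R_U=\log\PP(\tp\in\LT_U)+m_U .
\]
The main theorem of \cite{Lup22} concerns $\Gamma=\{-1,1\}$. It says that $R_U=0$, and that $|\tp|$ conditioned on $\LT_U$ is the absolute value of the GFF twisted by $U$. Note that $e^{-m_U}$ is the probability that $\LL^1$, and not $\LL^{1/2}$, has only trivial loops. The group $\{-1,1\}$ detects only parities. For instance it does not see a cycle that winds twice around an obstacle, and it gives only partial information on domains with several holes; see \cite[Sections 5.3 and 5.4]{Lup22}.

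Our main result removes the restriction on $\Gamma$. Split the Green's function as $G=\sum_{g\in\Gamma}G^g$, where $G^g(x,y)$ is the mass of the paths from $x$ to $y$ with holonomy $g$. Let $\kappa$ be the maximum of $W(x)/C(x,y)$ over neighbors $x,y\in V_{\rm int}$, and let
\[
\Theta_U=\sum_{x,y\in V_{\rm int}}(W(x)W(y))^{3/2}\sum_{g_1,g_2,g_3\text{ distinct}}G^{g_1}(x,y)G^{g_2}(x,y)G^{g_3}(x,y).
\]
Write $\LL^\alpha_{U,+}$ and $\LL^\alpha_{U,-}$ for the trivial and the non-trivial loops of $\LL^\alpha$.

\begin{thmm}\label{T1}
For every network, every group $\Gamma$ and every gauge field $U$, the following holds.
\begin{enumerate}
\item One has $0\leq R_U\leq 2\kappa\Theta_U$. In particular $\PP(\tp\in\LT_U)\geq e^{-m_U}$.
\item One has $R_U=0$ if and only if, for each $x\in V_{\rm int}$, the holonomies of the loops in $V_{\rm int}$ rooted at $x$ form a group of order at most $2$.
\item Let $\tilde\psi$ be $\tp$ conditioned on $\LT_U$, independent of the loop soups. Then, as measures,
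\[
\Law\big(\ell(\LL^{1/2}_{U,+})\big)\leq e^{R_U}\Law\big(\tfrac12\tilde\psi^2+\ell(\LL^{1/2}_{U,-})\big),\qquad
\Law\big(\tfrac12\tp^2\big)\leq e^{R_U}\Law\big(\tfrac12\tilde\psi^2+\ell(\LL^{1}_{U,-})\big).
\]
In each case the two laws are at total variation distance at most $1-e^{-R_U}$.
\end{enumerate}
\end{thmm}

For $\Gamma=\{-1,1\}$ one recovers the theorem of \cite{Lup22}, and the first inequality in (3) becomes an identity of Kassel and L\'evy \cite{KL21}; see Remark \ref{Rem}. The proof does not use a twisted field. It rests on an exact formula for the derivative of $R_U$ in the conductances.

Next we determine when the identities are restored in the scaling limit. Let $D\subset\R^d$, $d\geq2$, be a bounded Lipschitz domain and $\rho:\pi_1(D)\to\Gamma$ a homomorphism. Take unit conductances on $\Z^d$, and let $V_{\rm int}$ consist of the vertices at distance more than $1$ from $\R^d\setminus nD$. Let $U_n$ be a gauge field whose holonomy along loops is given by $\rho$. Let $\mu^{\rm loop}_D$ be the Brownian loop measure of $D$.

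\begin{thmm}\label{T2}
The convergence
\[
\lim_{n\to\infty}\PP(\tp\in\LT_{U_n})=\exp\big(-\mu^{\rm loop}_D(\rho(\wp)\neq1)\big)
\]
holds if and only if $d\geq6$ or the image of $\rho$ has at most two elements. In the remaining cases $\liminf R_{U_n}>0$. For $d\geq7$ one has $R_{U_n}=O(n^{6-d})$.
\end{thmm}

We then turn to the intensity doubling conjecture of \cite[Section 6]{Lup22}. The precise versions of the next statement are Theorems \ref{T3} and \ref{T4}.

\begin{thmm}
Consider the metric graph GFF in a large box of $\Z^d$.
\begin{enumerate}
\item If $d\geq6$, each sign cluster has essentially at most one macroscopic cycle, and these cycles converge to a Brownian loop soup of intensity $\alpha=1$. This statement fails for $2\leq d\leq5$.
\item If $d>8$, the clusters that have a macroscopic cycle converge for the Hausdorff distance to these Brownian loops, decorated with independent Brownian snakes. All the assertions of the conjecture hold.
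\end{enumerate}
\end{thmm}

Let us discuss earlier work. Werner \cite{Wer25} refined the $\{-1,1\}$-valued theorem: given the occupation field, the parities of the edge crossings form a uniform even subgraph of the clusters. From this, Lupu and Werner \cite{LW25} derived the doubling of the cycles for $d\geq7$, with bounds on the sizes of the loops involved that we do not recover. Their exponents degenerate at $d=6$, and their theorem does not identify the limit of the clusters. In Section \ref{S5} we borrow their distinction between cycles that meet a large loop and cycles that survive in a smaller domain. Large cycles in Bernoulli percolation are studied in \cite{CW25}.

In dimension $6$, Gao \cite{Gao26} found the order of the one-arm probability; see also \cite{RSZ26}. His proof uses Dynkin's isomorphism and a quantitative bound on an escape probability close to the $q_M$ of Lemma \ref{Lkey}. We need only a qualitative statement, which we obtain from a zero-one law. The idea that intersections at many scales improve a first moment bound is familiar in critical dimensions; see for instance \cite{ADC21}. The scaling limits for $d=3,4,5$ are studied in \cite{CD26,DPR26}. Super-Brownian limits for the sign clusters were predicted by Werner \cite{Wer21}. For high-dimensional Bernoulli percolation they were proved in \cite{BH26,CCFK26}. We rely on the one-arm estimates of Cai and Ding \cite{CD23,CD24} in Sections \ref{S43} and \ref{S6}, and the weighted one-arm probability used in Section \ref{S6} comes from \cite{CD24}. We do not identify the limit of the clusters, as opposed to their cycles, for $d\in\{6,7,8\}$.

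The plan is as follows. Section \ref{S2} gathers the known results that we use. Section \ref{S3} proves Theorem \ref{T1} and Section \ref{S4} proves Theorem \ref{T2}. Section \ref{S5} treats the cycles for $d\geq6$, and Section \ref{S6} the clusters for $d>8$.

\section{Preliminaries}\label{S2}

\subsection{Measures on paths}
We use the normalizations of \cite{Lup22}. For $x,y\in V_{\rm int}$, let $\mu^{x,y}$ be the measure on metric graph paths from $x$ to $y$, of total mass $G(x,y)$. A discrete skeleton $(x_0,\dots,x_k)$ in $V_{\rm int}$ has weight $\prod_{i=1}^kC(x_{i-1},x_i)/\prod_{i=0}^kW(x_i)$. Given the skeleton, the path alternates independent sojourns at the $x_i$ and crossings of the edges. The sojourn at $x_i$ reaches no other vertex, its law depends only on $x_i$, and its local time $T_i$ at $x_i$ is exponential of rate $W(x_i)$. In particular
\begin{equation}\label{hold}
\E[(2T_i)^{-1/2}]=\sqrt{\pi W(x_i)/2}.
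\end{equation}
Under $\mu^{\rm loop}$, a rooted skeleton $\gamma$ with $|\gamma|=k\geq2$ jumps has weight $k^{-1}\prod_{i=1}^kC(x_{i-1},x_i)/W(x_i)$. Holonomies, homotopy classes and diameters of loops refer to their skeletons. We write $X$ for the metric graph Brownian motion, $(X_i)$ for its skeleton, and $X[0,k]$ for its part up to the end of the $k$-th crossing.

\subsection{Isomorphism identities}
We write $\LL=\LL^{1/2}$ and use the coupling of \cite{Lup16}. Thus $\ell(\LL)=\tp^2/2$, the clusters of $\LL$ are the sign clusters, and their signs are independent and uniform. Moreover,
\begin{equation}\label{two}
\PP(x\lr y)=\frac2\pi\arcsin\frac{G(x,y)}{\sqrt{G(x,x)G(y,y)}}.
\end{equation}
For a finite union $A$ of paths or vertices, $\Cl(A)$ is the union of $A$ and of the clusters that meet it. We denote by $A^+$ the set of interior vertices that are equal or adjacent to a vertex of $A$. We write $A\lr B$ if $\Cl(A)\cap B\neq\emptyset$, and $A\sq B$ if $A^+\lr B^+$. Given the loops in $\Cl(A)$, the other loops form a soup of the loops that avoid $\Cl(A)$. We freely use the FKG inequality and the Mecke formula for Poisson processes \cite{LP18}.

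The BFS--Dynkin isomorphism \cite{BFS82,Dyn84} states that for $F\geq0$,
\begin{equation}\label{dyn}
\E\big[|\tp(x)\tp(y)|\ind_{x\lr y}F(\tp^2/2)\big]=\int\mu^{x,y}(d\wp)\,\E\big[F(\ell(\LL)+\ell(\wp))\big].
\end{equation}
Likewise, $\E[\tp(x_1)\cdots\tp(x_4)F(\tp^2/2)]$ is a sum over the three pairings, with one independent path added for each pair.

Let $\omega$ be the set of edges between interior vertices on which $\ell(\LL)$ has no zero. Let $\omega(\wp)$ be the same set for $\ell(\LL)+\ell(\wp)$. It contains $\omega$ and the edges crossed by $\wp$, and
\begin{equation}\label{adj}
\text{every edge of $\omega(\wp)\setminus\omega$ has an endpoint visited by $\wp$.}
\end{equation}

\subsection{FK-Ising representation}\label{S23}
Let $0\leq J(e)\leq C(e)$ on the edges between interior vertices, and let $k\geq0$ on $V_{\rm int}$. Consider the network with conductances $J$, completed by edges to the boundary so that the total conductance at $x$ is $W(x)+k(x)$. By \cite{LW16}, the law of $(h,\omega)$, where $h=|\tp|$ on $V_{\rm int}$, is proportional to
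\begin{equation}\label{FK}
2^{\#\text{clusters of }\omega}\prod_{e\in\omega}2\sinh\beta_e\prod_{e\notin\omega}e^{-\beta_e}\prod_{x\in V_{\rm int}}e^{-\frac12(W(x)+k(x))h(x)^2}dh(x),
\end{equation}
where $\beta_{\{a,b\}}=J(a,b)h(a)h(b)$. We write $\langle\cdot\rangle_{J,k}$ for the integral against \eqref{FK}, and $Z_{J,k}=\langle1\rangle_{J,k}$.

Let $\mu_{J,k}$ be the loop measure of this network, restricted to loops with at least one jump and viewed through skeletons and local times at vertices. Its density with respect to $\mu_{C,0}$ is $e^{-k\cdot\ell}\prod_e(J(e)/C(e))^{N_e}$, where $N_e$ counts the crossings of $e$. Moreover \cite{LJ11},
\begin{equation}\label{Z}
Z_{J,k}=Z_{0,k}\exp\big(\tfrac12\mu_{J,k}(1)\big).
\end{equation}
Given the discrete soup, $\omega$ consists of the crossed edges and of each other edge $\{a,b\}$ independently with probability $1-\exp(-2J(a,b)\sqrt{\ell^a\ell^b})$ \cite{Lup16}. By thinning the soup, we thus get for $k=0$ a coupling of all the configurations $\omega_J$ that is increasing in $J$.

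\subsection{The lattice $\Z^d$}
We use unit conductances and set $\|x\|=1+|x|$. The symbol $\lesssim$ hides constants independent of $n$. For $d\geq3$, $G(x,y)\lesssim\|x-y\|^{2-d}$. Cai and Ding \cite{CD23,CD24} proved that on $\Z^d$,
\begin{equation}\label{arm}
\PP(0\lr\partial[-n,n]^d)\asymp n^{1-d/2}\quad(3\leq d\leq5),\qquad \PP(0\lr\partial[-n,n]^d)\asymp n^{-2}\quad(d>6).
\end{equation}
Restricted to the loops of diameter larger than $rn$ in a box of side $O(n)$, the loop measure has bounded mass. After rescaling, it converges to the corresponding Brownian loop measure, with $dn^2$ jumps per unit of time \cite{LTF07,SS18}. For $d\geq4$, Brownian loops are simple, and independent ones are disjoint.

\section{Topological conditioning for an arbitrary gauge group}\label{S3}

\subsection{A differential identity}
Fix $J$ and $k$ as in Section \ref{S23}. In this subsection $\langle\cdot\rangle$, $Z$, $G^g$, $\mu^{x,y}$ and $m=m_{J,k}=\mu_{J,k}(\hol\neq1)$ all refer to that network. Let $\Triv$ be the set of configurations $\omega$ with only trivial clusters. For $\omega\in\Triv$, all paths in $\omega$ from $x$ to $b$ have the same holonomy $\hol_\omega(x,b)$.

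Fix $x\in V_{\rm int}$. For an oriented edge $(a,b)$, let $\Piv(a,b)$ be the event that $\omega\in\Triv$, that $x,a,b$ are in one cluster, and that adding the edge $\{a,b\}$ makes this cluster non-trivial. On this event,
\[
g_1=\hol_\omega(x,b)\quad\text{and}\quad g_2=\hol_\omega(x,a)U(a,b)
\]
are distinct. For an interior neighbor $y$ of $x$, set
\begin{equation}\label{S}
S_{x,y}=2\sum_{(a,b)}J(a,b)\Big\langle h(x)h(a)\ind_{\Piv(a,b)}\,\mu^{b,y}\big(\wp:\ g_i\hol(\wp)U(y,x)\neq1\text{ for }i=1,2\big)\Big\rangle.
\end{equation}

\begin{prop}\label{Pdiff}
One has
\[
\frac{\partial}{\partial J(x,y)}\Big(\frac{e^m\langle\ind_{\Triv}\rangle}{Z}\Big)=\frac{e^mS_{x,y}}{Z}\geq0 .
\]
\end{prop}

\begin{proof}
Let $e=\{a,b\}$. Since $(2\sinh\beta)'=2\sinh\beta+2e^{-\beta}$, differentiating in $\beta_e$ the sum of a function $f(\omega)$ against the weights \eqref{FK} amounts to replacing $f$ by
\[
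D_ef(\omega)=(1+\ind_{a\lr b})f(\omega\cup\{e\})-f(\omega).
\]
Let $f_{b,g}$ be the indicator of $\{\omega\in\Triv,\ x\lr b,\ \hol_\omega(x,b)=g\}$. We claim that
\begin{equation}\label{Df}
D_ef_{b,g}=f_{a,gU(b,a)}-\ind_{\Piv(a,b)}(\ind_{g=g_1}+\ind_{g=g_2}).
\end{equation}
Both sides vanish outside $\Triv$, so let $\omega\in\Triv$. If $a\nlr b$, then $f_{b,g}(\omega\cup\{e\})=f_{b,g}(\omega)+f_{a,gU(b,a)}(\omega)$. If $a\lr b$ and $\omega\cup\{e\}\in\Triv$, then $D_ef_{b,g}=f_{b,g}=f_{a,gU(b,a)}$. If $a\lr b$ and $\omega\cup\{e\}\notin\Triv$, then $D_ef_{b,g}=-f_{b,g}$. In each case \eqref{Df} holds.

Set $F(b,g)=\langle h(x)h(b)f_{b,g}\rangle$ and
\[
\Pi(b,g)=\sum_aJ(a,b)\big\langle h(x)h(a)\ind_{\Piv(a,b)}(\ind_{g=g_1}+\ind_{g=g_2})\big\rangle .
\]
We integrate by parts in $h(b)$ the function $h(x)f_{b,g}$. There is no boundary term at $h(b)=0$. If $b=x$, this is due to the factor $h(x)$. Otherwise some edge at $b$ is open, and its weight vanishes. With \eqref{Df} we get
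\[
(W(b)+k(b))F(b,g)-\sum_aJ(a,b)F(a,gU(b,a))=\ind_{(b,g)=(x,1)}\langle\ind_{\Triv}\rangle-\Pi(b,g).
\]
The operator on the left is minus the generator of the killed walk that records its holonomy. As $F$ has finite support, we can invert it:
\begin{equation}\label{SD}
F(y,g)=\langle\ind_{\Triv}\rangle G^g(x,y)-\sum_{b,g'}\Pi(b,g')\,G^{g'^{-1}g}(b,y).
\end{equation}

Let $\chi(1)=1$ and $\chi(g)=-1$ for $g\neq1$. The same three cases give $D_{\{x,y\}}\ind_{\Triv}=\sum_g\chi(gU(y,x))f_{y,g}$. Therefore
\[
\frac{\partial\langle\ind_{\Triv}\rangle}{\partial J(x,y)}=\sum_g\chi(gU(y,x))F(y,g).
\]
On the other hand, $\log Z-m=\log Z_{0,k}+\frac12\mu_{J,k}(\chi(\hol))$ by \eqref{Z}. Opening the loops at a crossing of $\{x,y\}$, in either direction, gives
\[
\frac{\partial(\log Z-m)}{\partial J(x,y)}=\sum_g\chi(gU(y,x))G^g(x,y).
\]
Now insert \eqref{SD}. Since $g_1\neq g_2$, for any $g$ at most one of $g_1g$ and $g_2g$ equals $1$. So $-\chi(g_1g)-\chi(g_2g)$ equals $2$ if both differ from $1$, and equals $0$ otherwise. Hence $\partial\langle\ind_{\Triv}\rangle=\langle\ind_{\Triv}\rangle\,\partial(\log Z-m)+S_{x,y}$, which is the claim.
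\end{proof}

In particular, for $k=0$, the function $R(J)=\log\PP(\omega_J\in\Triv)+m_{J,0}$ satisfies
\begin{equation}\label{dR}
R(0)=0,\qquad R(C)=R_U,\qquad\frac{\partial R}{\partial J(x,y)}=\frac{S_{x,y}}{\langle\ind_{\Triv}\rangle}\geq0 .
\end{equation}

\subsection{The lower bound and the conditional law}

\begin{proof}[Proof of Theorem \ref{T1}, except for the upper bound on $R_U$]
By \eqref{dR}, $R_U\geq0$. The two elements $g_i\hol(\wp)U(y,x)$ in \eqref{S} are distinct holonomies of loops rooted at $x$. If all holonomy groups have order at most $2$, one of the two equals $1$. Then $S\equiv0$ and $R_U=0$. Conversely, suppose that some component of $V_{\rm int}$ has a larger holonomy group. It contains a non-trivial simple cycle. Let $\{x,y\}$ be an edge of this cycle. The other edges of the cycle form a configuration in $\Piv(x,y)$, and paths from $y$ to $y$ realize at least three holonomies. So $S_{x,y}>0$ for $J=tC$, $t>0$, and $R_U>0$. This proves (2).

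For (3), integrate Proposition \ref{Pdiff} along $J=tC$ and multiply by $Z_{C,k}e^{-m_{C,k}/2}$. By \eqref{Z},
\begin{multline}\label{Lap}
e^{m_{C,k}/2}\langle\ind_{\Triv}\rangle_{C,k}-e^{-m_{C,k}/2}Z_{C,k}\\
=\int_0^1\exp\Big(\tfrac12m_{tC,k}+\tfrac12(\mu_{C,k}-\mu_{tC,k})(\hol=1)\Big)\sum_{\{x,y\}}C(x,y)S_{x,y}(tC,k)\,dt.
\end{multline}
Consider the functions of $k$ that are Laplace transforms of finite positive measures on $\R_+^{V_{\rm int}}$. This class is stable under sums, products, exponentials and mixtures. It contains $\langle f\rangle_{J,k}$ for integrable $f(h,\omega)\geq0$, the mass of any set of paths under $\mu^{b,y}$, and both terms in the exponential, since $\mu_{C,0}\geq\mu_{tC,0}$. So it contains the right-hand side of \eqref{Lap}. The left-hand side, divided by $e^{-m_U/2}Z_{C,0}$, equals
\[
e^{R_U}\E\big[e^{-k\cdot(\tilde\psi^2/2+\ell(\LL^{1/2}_{U,-}))}\big]-\E\big[e^{-k\cdot\ell(\LL^{1/2}_{U,+})}\big].
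\]
By injectivity of the Laplace transform, the first inequality of (3) holds for the fields restricted to $V_{\rm int}$. Subdividing edges changes neither the metric graph objects nor $R_U$. So the inequality holds for all finite-dimensional marginals, and hence for the laws of the continuous fields. Adding an independent copy of $\ell(\LL^{1/2}_{U,-})$ gives the second inequality.
\end{proof}

\begin{rem}\label{Rem}
For $\Gamma=\{-1,1\}$, \eqref{Lap} reads $\langle\ind_{\Triv}\rangle_{C,k}=e^{-m_{C,k}}Z_{C,k}$. The right-hand side is the partition function of the twisted GFF with killing $k$; see \cite{KL21} and \cite[Corollary 2.3]{Lup22}. So $\tilde\psi^2$ and the square of the twisted GFF have the same Laplace transform, on every subdivision.
\end{rem}

\subsection{Chords and the upper bound}
From now on $k=0$. Let $\mathcal E(a,b,g)$ be the event that the cluster of $a$ is trivial and contains a path from $a$ to $b$ with holonomy $g$.

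\begin{lemma}\label{Ltwo}
For every decreasing event $H$ depending on $\omega$,
\[
\PP(\mathcal E(a,b,g)\cap H)\leq\tfrac\pi2\sqrt{W(a)W(b)}\,G^g(a,b)\,\PP(H).
\]
\end{lemma}

\begin{proof}
For $a=b$ this follows from $W(a)G^1(a,a)\geq1$. For $a\neq b$, apply \eqref{dyn} to the indicator of the event divided by $h(a)h(b)$. The path $\wp$ lies in the cluster of $a$ in $\omega(\wp)$, which forces $\hol(\wp)=g$. Also, $\omega(\wp)\in H$ implies $\omega\in H$. Finally, bound $h(a)$ and $h(b)$ from below using the first and last sojourns of $\wp$, and apply \eqref{hold}.
\end{proof}

Let $\gamma$ be a discrete loop and let $i\neq j$ be two times. A \emph{chord} from $\gamma_i$ to $\gamma_j$ is a path $\pi$ between these vertices, possibly without edges, with two properties. First, all its edges except possibly the last one are in $\omega$. Second, $\pi$ and the two arcs of $\gamma$ from $\gamma_i$ to $\gamma_j$ have three distinct holonomies. Only non-trivial loops can have chords.

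\begin{prop}\label{Pchord}
One has
\[
R_U\leq\int\mu^{\rm loop}(d\gamma)\sup_{0<t\leq1}\PP\big(\gamma\text{ has a chord in }\omega_{tC}\ \big|\ \omega_{tC}\in\Triv\big).
\]
\end{prop}

\begin{proof}
Take $J=tC$ and apply \eqref{dyn} to the pair $(x,a)$ in \eqref{S}. This produces a path $\wp_1$ from $x$ to $a$ such that $\omega(\wp_1)\in\Piv(a,b)$, and $g_2=\hol(\wp_1)U(a,b)$. In particular $\omega\in\Triv$. Concatenate $\wp_1$, the jump $(a,b)$ and the path $\wp$ of \eqref{S}. The weights combine into $\mu^{x,y}$, summed over the choice of a marked jump.

For a given concatenated path and a given soup, at most one jump can be the marked one. Indeed, $\omega(\wp_1)$ increases as $\wp_1$ is extended, and it is no longer in $\Triv$ after a marked jump.

Close the path into a loop $\gamma$ with the jump $(y,x)$. Follow a path of $\omega(\wp_1)$ from $b$ towards $x$ until it first reaches a vertex $v$ of $\wp_1$, and call this path $\pi$. By \eqref{adj}, all its edges except possibly the last are in $\omega$. Let $q$ be the holonomy of $\wp_1$ up to a visit of $v$. Then $\pi$ and the two arcs of $\gamma$ from $b$ to $v$ have holonomies
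\[
g_1^{-1}q,\qquad g_2^{-1}q,\qquad\hol(\wp)U(y,x)q.
\]
These are distinct, by the conditions in \eqref{S}. So $\pi$ is a chord, and $S_{x,y}/\langle\ind_{\Triv}\rangle$ is at most twice the integral under $\mu^{x,y}$ of $p_t(\gamma)$, the conditional probability in the statement. Summing over the edges, \eqref{dR} gives
\[
\frac{d}{dt}R(tC)\leq\int\mu^{\rm loop}(d\gamma)\,|\gamma|\,t^{|\gamma|-1}p_t(\gamma).
\]
It remains to integrate over $t\in[0,1]$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T1}]
Suppose that there is a chord from $a$ to $b$ with holonomy $g$. Then either $(b,g)=(a,1)$, or $\mathcal E(a,u,gU(b,u))$ holds for an interior neighbor $u$ of $b$. We have $\sqrt{W(u)}\leq\kappa\,C(u,b)/\sqrt{W(b)}$ and
\[
\ind_{(b,g)=(a,1)}+\sum_uC(u,b)G^{gU(b,u)}(a,u)=W(b)G^g(a,b).
\]
Since $G^g$ increases with $J$, Lemma \ref{Ltwo} bounds the conditional probability of such a chord by $\frac\pi2\kappa\sqrt{W(a)W(b)}\,G^g(a,b)$, for every $t$. Under $\mu^{\rm loop}$, the number of pairs of times at which $\gamma$ is at $a$ and at $b$, with arcs of holonomies $g'$ and $g''$, has integral at most $W(a)W(b)G^{g'}(a,b)G^{g''}(a,b)$. So the chords from $a$ to $b$ contribute to Proposition \ref{Pchord} at most $2\kappa$ times the term $(a,b)$ of $\Theta_U$.
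\end{proof}

\section{Scaling limits and the role of dimension six}\label{S4}

\subsection{Connections between independent paths}
In this subsection $\LL$ is the soup on the whole of $\Z^d$, which contains the soups of all subgraphs. Walks are identified with their sets of vertices. We fix $L>0$.

\begin{lemma}\label{Lkey}
Let $d\geq6$ and $\delta>0$. Let $X,X'$ be simple random walks with $n^2$ steps, started uniformly in $[-Ln,Ln]^d$, with $X,X',\LL$ independent. Then
\[
p_n=\PP\big(\operatorname{dist}(X,X')\geq\delta n,\ X\sq X'\big)\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
By \eqref{two}, $p_n\lesssim n^{6-d}$, so we may assume $d=6$. Let $Y,Y'$ be independent infinite walks from $y,y'$, and let
\[
\mathcal I=\bigcap_{m\geq0}\{Y[m,\infty)\sq Y'[m,\infty)\}.
\]
The function $\PP_{y,y'}(\mathcal I\mid\omega)$ is bounded and harmonic in each of $y$ and $y'$, so it does not depend on them. By martingale convergence it equals $\ind_{\mathcal I}$. It is also a translation invariant function of $\omega$, so it is deterministic, by ergodicity. Thus $\PP(\mathcal I)\in\{0,1\}$. We conclude in both cases.

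\emph{Suppose that $\PP(\mathcal I)=0$.} By the local limit theorem, the uniform law on $[-Ln,Ln]^d$ is bounded by a constant times the sum of the laws of $Y_{n^2}$ and $Y_{n^2+1}$. Hence $p_n\lesssim\PP(Y[n^2,\infty)\sq Y'[n^2,\infty))\to0$.

\emph{Suppose that $\PP(\mathcal I)=1$.} A walk that comes within distance $1$ of a given set at arbitrarily large times hits this set at arbitrarily large times, a.s. So for every $m$, $Y$ hits a cluster that comes within distance $1$ of $Y'[m,\infty)$. By the same fact applied to $Y'$, a.s.\ $Y\lr Y'[1,\infty)$. Therefore
\[
q_M=\max_{|y-y'|\leq1}\PP_{y,y'}\big(Y[0,M]\nlr Y'[1,M]\big)\longrightarrow0\qquad(M\to\infty).
\]
On the event defining $p_n$, take $u\in X^+$ whose cluster comes within distance $1$ of $X'$. Let $j$ be the first time at which this happens, and let $z$ be a vertex of this cluster with $|z-X'_j|\leq1$. The times $j<M$ contribute $O(Mn^{-2})$ to $p_n$. For $j\geq M$, the cluster avoids $\sigma=\{X'_{j-1},\dots,X'_{j-M}\}$.

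Condition on $X,X'$ and apply \eqref{dyn} to the pair $(z,u)$. Under $\mu^{z,u}/G(z,u)$, the factor $1/(h(z)h(u))$ is bounded in $L^{3/2}$, thanks to the first and last sojourns. The first $M$ steps have density $G(Y_M,u)/G(z,u)\lesssim1$ with respect to a walk $Y$ from $z$, for $n$ large. By H\"older's inequality,
\[
\PP(z\lr u,\ z\nlr\sigma)\lesssim n^{-4}\,\PP_z(Y[0,M]\nlr\sigma)^{1/3}.
\]
The right-hand side depends only on $\sigma-z$, and the reversed increments of $X'$ are those of a simple random walk. There are $O(n^4)$ choices for $(u,j,z)$. By Jensen's inequality, $\limsup p_n\lesssim q_M^{1/3}$, with a constant independent of $M$. Let $M\to\infty$.
\end{proof}

Let $\mu_n^r$ be the loop measure restricted to the loops in $[-Ln,Ln]^d$ of diameter larger than $rn$.

\begin{cor}\label{Ckey}
Let $d\geq6$ and $r,\delta>0$. As $n\to\infty$,
\begin{enumerate}
\item $\mu_n^r\otimes\PP\,(\exists\,a,b\in\gamma:\ |a-b|\geq\delta n,\ a\sq b)\to0$;
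\item $\mu_n^r\otimes\mu_n^r\otimes\PP\,(\gamma\sq\gamma')\to0$.
\end{enumerate}
\end{cor}

\begin{proof}
We use the convergence to Brownian loops to discard a set of arbitrarily small mass. We may then assume that the lengths are comparable to $n^2$ and, in (2), that $\operatorname{dist}(\gamma,\gamma')\geq\delta n$ for some $\delta>0$. We may also assume that all arcs of $3\lfloor\varepsilon n\rfloor^2$ steps have diameter at most $\delta n/4$, for some small $\varepsilon$. Cover the loops by boundedly many arcs of $\lfloor\varepsilon n\rfloor^2$ steps. Two of these arcs are at distance at least $\delta n/2$ and related by $\sq$. In (1), they are separated on both sides by at least $\lfloor\varepsilon n\rfloor^2$ steps. The heat kernel across each of the two gaps is $O(n^{-d})$. So the joint distribution of the two arcs is bounded by a constant times that of two independent walks with uniform starting points. Apply Lemma \ref{Lkey}.
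\end{proof}

\subsection{The case of dimensions $d\geq6$}

\begin{prop}\label{Phigh}
Let $d\geq6$ and $V_{\rm int}\subset[-Ln,Ln]^d$. Let $U_n$ be gauge fields for which all loops of diameter at most $rn$ are trivial, with $r>0$ fixed. Then $m_{U_n}$ is bounded, $R_{U_n}\lesssim n^{6-d}$, and $R_{U_n}\to0$.
\end{prop}

\begin{proof}
We have $m_{U_n}\leq\mu_n^r(1)\lesssim1$. Let $\delta\leq r/4$ and $|a-b|\leq\delta n$. The paths from $a$ to $b$ that stay within distance $rn/2$ of $a$ all have the same holonomy. The other paths have total mass $O(n^{2-d})$. So these pairs $(a,b)$ contribute to $\Theta_{U_n}$ at most a constant times
\[
\sum_{|a-b|\leq\delta n}\|a-b\|^{2-d}\,n^{4-2d}\lesssim\delta^2n^{6-d}.
\]
The pairs with $|a-b|>rn/4$ contribute $O(n^{2d}n^{3(2-d)})$. Thus $R_{U_n}\lesssim n^{6-d}$.

For $d=6$ we return to Proposition \ref{Pchord}. The chords whose ends are within distance $\delta n$ contribute $O(\delta^2)$. For the other chords, we remove the conditioning at the cost of a factor $e^{m_{U_n}}$, by Theorem \ref{T1}, and use the monotonicity of $\omega_J$. Their contribution tends to $0$ by Corollary \ref{Ckey}(1). Let $\delta\to0$.
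\end{proof}

\subsection{The case of dimensions $d\leq5$}\label{S43}

\begin{lemma}\label{Lglue}
Let $2\leq d\leq5$, and let $V_{\rm int}=\Lambda$ be a cube of side $n$. Let $X,X'$ be walks started uniformly in $\Lambda$ and killed when they leave it, with $X,X',\LL$ independent. For $n$ large, some cluster contains a vertex of each walk with probability at least $c_0=c_0(d)>0$.
\end{lemma}

\begin{proof}
For $d=2$ the walks intersect with probability bounded from below. Let $d\geq3$. Take two subcubes $B_1,B_2$ of side $n/10$, at distance at least $n/10$ from each other and from the boundary. For a cluster $\LC$, let $s(\LC)=n^{-d-2}|\LC\cap B_1||\LC\cap B_2|$, counting vertices. By \eqref{two}, $\E\sum s(\LC)\gtrsim1$. By \eqref{arm},
\[
\E\sum\sqrt{s(\LC)}\leq n^{-d/2-1}\,\E\sum_{s(\LC)>0}|\LC\cap(B_1\cup B_2)|\lesssim1 .
\]
H\"older's inequality gives $\E\sum s(\LC)^2\gtrsim1$. So the expected number of quadruples of vertices in a common cluster is $\gtrsim n^{2d+4}$. Those with a repeated vertex contribute $O(n^{2d+2})$. By the four-point form of \eqref{dyn}, together with \eqref{hold} and \eqref{adj}, the others contribute at most a constant times
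\[
\sum_{x_1,\dots,x_4}\mu^{x_1,x_2}\otimes\mu^{x_3,x_4}\otimes\PP\,(\wp\sq\wp')\lesssim n^{2d}\,\E[\tau\tau';\,X\sq X'],
\]
where $\tau,\tau'$ are the exit times. Since $\E[\tau^2]\lesssim n^4$, the Cauchy--Schwarz inequality gives $\PP(X\sq X')\gtrsim1$. A walk adjacent to a set of vertices enters it at the next step with probability at least $1/(2d)$. Apply this to $X$ and then to $X'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Since $D$ is Lipschitz, its loops of small enough diameter are contractible, and $m_{U_n}\to\mu^{\rm loop}_D(\rho(\wp)\neq1)<\infty$. By Theorem \ref{T1}(2) and Proposition \ref{Phigh}, it remains to show that $R_{U_n}\gtrsim1$ when $d\leq5$ and the image of $\rho$ has at least three elements.

Fix a closed ball $B\subset D$ and a point $o\in D\setminus B$. Let $J$ equal $t$ on the edges in $nB$ and $1$ elsewhere, with $1-n^{-2}\leq t\leq1$. There are order $n^d$ edges in $nB$. By \eqref{dR}, it is enough to show that $S_{x,y}/Z\gtrsim n^{2-d}$ for each of them, uniformly in $t$. Paths with $O(n^2)$ steps have the same weight as for $t=1$, up to a constant. So the usual lower bounds for a walk following a fixed curve in $D$ apply.

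\emph{Step 1.} From any vertex of $nB$, each of three fixed homotopy classes of paths to $y$, with distinct holonomies, has mass $\gtrsim n^{2-d}$. The condition in \eqref{S} excludes only two holonomies. By the Markov property at the hitting time of $nB$, the mass in \eqref{S} is
\[
\gtrsim n^{2-d}\,\PP_b(\text{the walk hits }nB)\gtrsim n^{-d}\sum_{z\in nB}G(b,z).
\]
Sum \eqref{SD} over $g$ and use \eqref{dyn}. This gives
\[
\sum_{b,g}\Pi(b,g)G(b,z)=Z\int\mu^{x,z}(d\wp)\,\PP(\omega\in\Triv,\ \omega(\wp)\notin\Triv).
\]
Consequently,
\begin{equation}\label{Slow}
S_{x,y}/Z\gtrsim n^{-d}\sum_{z\in nB}\int\mu^{x,z}(d\wp)\,\PP(\omega\in\Triv,\ \omega(\wp)\notin\Triv).
\end{equation}

\emph{Step 2.} Let $\Lambda$ be the cube of side $\varepsilon n$ centered at $no$, with $\varepsilon$ small. In \eqref{Slow} we keep only the paths made of the following five pieces:
\begin{itemize}
\item a path of $n^2$ or $n^2+1$ steps from $x$ to a vertex of $\Lambda$;
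\item a walk $X$ until it leaves $\Lambda$;
\item a path of $n^2$ or $n^2+1$ steps that follows a fixed loop at $o$ of non-trivial holonomy and ends at a vertex of $\Lambda$;
\item a walk $X'$ until it leaves $\Lambda$;
\item a path to $z$.
\end{itemize}
The first and third pieces have weight $\gtrsim n^{-d}$ for each choice of their endpoint. The last has mass $\gtrsim n^2$ after summing over $z$. Each path has at most four such decompositions. Let $H$ be the event that $X$ and $X'$ are joined by a path of $\omega$ inside $\Lambda$. On $H$ we have $\omega(\wp)\notin\Triv$. So $S_{x,y}/Z\gtrsim n^{2-d}\,\PP(\omega\in\Triv,\,H)$, with $X,X'$ as in Lemma \ref{Lglue} and a constant depending on $\varepsilon$.

\emph{Step 3.} In the coupling of Section \ref{S23}, let $\omega_{\rm in}$ correspond to keeping only the edges with both endpoints in $\Lambda$, and $\omega_{\rm out}$ to keeping only those with no endpoint in $\Lambda$. These are independent subsets of $\omega$. Let $\Delta$ be the mass of the non-trivial loops that visit $\Lambda$. Since $R$ is increasing, $\PP(\omega\in\Triv)\geq e^{-\Delta}\PP(\omega_{\rm out}\in\Triv)$. By Lemma \ref{Lglue} applied to $\omega_{\rm in}$,
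\begin{align*}
\PP(\omega\in\Triv,\,H)&\geq c_0\,\PP(\omega_{\rm out}\in\Triv)-\PP(\omega_{\rm out}\in\Triv,\ \omega\notin\Triv)\\
&\geq(c_0-1+e^{-\Delta})\,\PP(\omega_{\rm out}\in\Triv).
\end{align*}
The last probability is at least $e^{-m_{U_n}}$. Brownian loops do not visit $o$, so $\limsup_n\Delta\to0$ as $\varepsilon\to0$. Since $c_0$ does not depend on $\varepsilon$, a small fixed $\varepsilon$ gives the result.
\end{proof}

\section{Intensity doubling in dimensions $d\geq6$}\label{S5}

\subsection{Statement}
Let $Q=(-1,1)^d$ and $V_{\rm int}=nQ\cap\Z^d$. In this section we rescale space by $1/n$. The abbreviation w.h.p.\ means outside a set whose probability, or mass, tends to $0$ as $n\to\infty$.

For a path $c$, let $c^\eta$ be its open $\eta$-neighborhood in $\R^d$. A closed path $c$ is \emph{$\eta$-thin} if it is contractible in $c^\eta$. A cluster is $\eta$-thin if all its closed paths are. A loop $\gamma$ contained in a cluster is an \emph{$\eta$-core} of this cluster if every closed path $c$ in the cluster is either $\eta$-thin or freely homotopic in $c^\eta$ to a non-zero power of $\gamma$. Let $\LM(\delta)$ be the family of loops of $\LL$ with diameter larger than $\delta$.

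\begin{thm}\label{T3}
Let $d\geq6$ and $\delta>0$. On an extension of the probability space there is a copy $\LM'(\delta)$ of $\LM(\delta)$, independent of $\LM(\delta)$, with the following properties for every $\eta>0$.
\begin{enumerate}
\item W.h.p.\ the loops of $\LM(\delta)\cup\LM'(\delta)$ lie in pairwise distinct sign clusters of $\tp$.
\item W.h.p.\ each of them is an $\eta$-core of its cluster.
\item W.h.p.\ all other sign clusters are $2\delta$-thin.
\item Up to an error $o(1)$ in total variation, given $\tp^2$ and $\LM(\delta)\cup\LM'(\delta)$, the loops are assigned to $\LM(\delta)$ or $\LM'(\delta)$ by independent fair coins.
\end{enumerate}
For $2\leq d\leq5$ and small $\delta$, (1) fails already for $\LM(\delta)$.
\end{thm}

The family $\LM(\delta)\cup\LM'(\delta)$ converges to the loops of diameter larger than $\delta$ in the Brownian loop soup $\LL^1_Q$ of intensity $\mu^{\rm loop}_Q$.

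\subsection{Free families of loops}
Let $d\geq6$. Call a random family of loops $\LF$, coupled with $\LL$, \emph{free} if w.h.p.\ $\ell(\LL)=\ell(\Psi)+\ell(\LF)$, where:
\begin{itemize}
\item $\LF$ is a Poisson process of intensity at most $\mu^r_n$, for some fixed $r>0$;
\item $\Psi$ is independent of $\LF$, and its law has a density bounded uniformly in $n$ with respect to the law of $\LL$.
\end{itemize}
For example, $\LM(r)$ is free. By Corollary \ref{Ckey}(2) and \eqref{adj}, w.h.p.\ the loops of a free family lie in distinct clusters, and the cluster of $\gamma\in\LF$ is its cluster in $\Psi\cup\{\gamma\}$.

Let $O,O'$ be bounded open sets with $\overline O\subset O'$. Let $\LL_O\subset\LL$ be the soup of the network whose interior vertices are those in $O\cap Q$. Let $\LL_{O,-}$ consist of its loops that are not contractible in $O'$.

\begin{lemma}\label{Lghost}
There is a copy $\LL'_{O,-}$ of $\LL_{O,-}$ such that $\LF_{O}=\LL_{O,-}\cup\LL'_{O,-}$ is free, with $\Psi$, $\LL_{O,-}$ and $\LL'_{O,-}$ independent. W.h.p.\ every cluster of $\LL_O$ that contains a closed path not contractible in $O'$ contains a loop of $\LF_O$.
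\end{lemma}

\begin{proof}
Take the gauge field whose holonomy is the homotopy class in $O'$. Proposition \ref{Phigh} applies to it. Let $\Psi_O$ be distributed as $\LL_O$ conditioned to have only trivial clusters. By Theorem \ref{T1}(1), this event has probability bounded from below. By Theorem \ref{T1}(3), we can couple $\LL_O\setminus\LL_{O,-}$ with an independent pair $(\Psi_O,\LL'_{O,-})$ so that w.h.p.
\[
\ell(\LL_O\setminus\LL_{O,-})=\ell(\Psi_O)+\ell(\LL'_{O,-}).
\]
We do so independently of $\LL_{O,-}$ and $\LL\setminus\LL_O$, and set $\Psi=\Psi_O\cup(\LL\setminus\LL_O)$. When the identity holds, a cluster of $\LL_O$ without a loop of $\LF_O$ is a cluster of $\Psi_O$, and so is trivial.
\end{proof}

\begin{lemma}\label{Lcover}
For every $\eta>0$ there are finitely many free families, their number not depending on $n$, such that w.h.p.\ every cluster that is not $\eta$-thin contains a loop from one of them.
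\end{lemma}

\begin{proof}
Fix a grid of closed cubes of diameter $\eta/4$. Given a path $c$, let $O$ and $O'$ be the $\eta/4$- and $\eta/2$-neighborhoods of the union of the cubes that meet $c$. There are finitely many possible pairs $(O,O')$, and $O'\subset c^\eta$. Suppose that $c$ is a closed path in a cluster and is not $\eta$-thin. Then it is not contractible in $O'$. Either it meets a loop of $\LM(\eta/8)$, or it lies in a cluster of $\LL_O$. So we can take $\LM(\eta/8)$ and the families $\LF_O$.
\end{proof}

\begin{lemma}\label{Lcore}
Let $\LF$ be free and $\eta>0$. W.h.p.\ every loop of $\LF$ is an $\eta$-core of its cluster.
\end{lemma}

\begin{proof}
It is enough to consider a loop $\gamma$ in $Q$ distributed according to $\mu_n^r$, independent of $\LL$, and its cluster in $\LL\cup\{\gamma\}$. Apply Corollary \ref{Ckey}(2) to $\gamma$ and the loops of $\LM(\eta/20)$, and also to $\gamma$ and the families of Lemma \ref{Lcover} with parameter $\eta/20$. We get that w.h.p.\ the clusters of $\LL$ that meet $\gamma^+$ are $\eta/20$-thin and contain no loop of $\LM(\eta/20)$. We work on this event.

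Let $\pi$ be a path in $\omega$ between $a,b\in\gamma^+$, and fix $\varepsilon<\eta/20$. By Corollary \ref{Ckey}(1), w.h.p.\ $|a-b|\leq\varepsilon$ for all such paths. Associate $O$ and $O'\subset\pi^{\eta/2}$ to $\pi$ as in the previous proof, with $\eta/2$ in place of $\eta$. Then $\pi$ lies in a cluster of $\LL_O$, and this cluster is trivial for the homotopy in $O'$.

Suppose that $\pi$ is not homotopic in $O'$ to the segment $[a,b]$. Then $\mathcal E(a,b,g)$ holds in $\LL_O$, for a class $g$ all of whose paths leave the ball of radius $\eta/8$ around $a$. For given $a$ and $b$, Lemma \ref{Ltwo} bounds the probability of this by $O(n^{2-d})$, after summing over $g$ and $O$. Under $\mu_n^r$, the number of pairs $a,b\in\gamma^+$ with $|a-b|\leq\varepsilon$ has integral $\lesssim n^d(\varepsilon n)^2n^{2-d}$ for small $\varepsilon$, because one of the two arcs is macroscopic. So the exceptional set has mass $O(\varepsilon^2n^{6-d})$.

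Brownian loops are simple. Hence, outside a set whose mass tends to $0$ as $n\to\infty$ and then $\varepsilon\to0$, any two times at which $\gamma$ is at points within distance $2\varepsilon$ bound an arc of diameter at most $\eta/4$.

Now let $c$ be a closed path in the cluster of $\gamma$. By a homotopy inside its range, we may assume that it is a nearest-neighbor path in $\omega(\gamma)$. If it avoids the vertices of $\gamma$, then by \eqref{adj} it lies in a cluster of $\LL$ that meets $\gamma^+$, and it is $\eta$-thin. Otherwise cut $c$ at its visits to $\gamma$, and choose a corresponding time of $\gamma$ for each visit. Apart from its first and last edges, each piece is a path $\pi$ as above. So each piece is homotopic in $c^\eta$, with fixed ends, to an arc of $\gamma$ between the chosen times. Thus $c$ is homotopic in $c^\eta$ to $\gamma\circ\theta$, where $\theta$ is a continuous map between circles. If $\theta$ has degree $0$, then $\gamma\circ\theta$ is contractible in its own range. Otherwise $\theta$ is onto, and $\gamma\circ\theta$ is homotopic in its range to a non-zero power of $\gamma$.
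\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Fix $\varepsilon>0$. Consider $\LM(\delta)$ and the families of Lemma \ref{Lcover} with parameter $\delta$. The projection of a Brownian loop on the first two coordinates avoids any fixed countable set, and has non-zero index on some open set. So there are a finite set $P\subset\R^2$ and $s\in(0,1)$ such that, with probability at least $1-\varepsilon$ for $n$ large, every loop in these families has the following property. Its projection stays at distance more than $4s$ from $P$ and has non-zero index around a point of $P$. Let $O\subset2Q$ and $O'\subset3Q$ consist of the points whose projection is at distance more than $2s$, respectively $s$, from $P$.

We claim that on this event, w.h.p., every cluster $\LC$ that is not $\delta$-thin contains a loop of $\LF_O$. The cluster contains a loop $\gamma$ from the above families. Then $\gamma^s\subset O$, and $\gamma$ is not contractible in $O'$. If $\LC$ contains no loop of $\LM(s)$, then $\gamma$ lies in a cluster of $\LL_O$, and Lemma \ref{Lghost} applies. If $\LC$ contains $\gamma'\in\LM(s)$, then $\gamma'$ is an $s$-core by Lemma \ref{Lcore}. So $\gamma$ is homotopic in $\gamma^s$ to a non-zero power of $\gamma'$, and $\gamma'\in\LL_{O,-}$. This proves the claim.

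The family $\LF_O$ is free, so w.h.p.\ its loops lie in distinct clusters and are $\eta$-cores. For $\eta<\delta$, a cluster with an $\eta$-core of diameter at most $\delta$ is $2\delta$-thin. Given $(\Psi,\LF_O)$, the splitting of $\LF_O$ into $\LL_{O,-}$ and $\LL'_{O,-}$ is by fair coins. Hence the loops of diameter larger than $\delta$ in $\LL_{O,-}$ and $\LL'_{O,-}$ satisfy (1)--(4), up to an error $O(\varepsilon)+o(1)$. These two families are independent and have the same law, and the first equals $\LM(\delta)$ with probability at least $1-\varepsilon$. By a maximal coupling given $\LM(\delta)$, we can modify the second on an event of probability $O(\varepsilon)$ so that it becomes an independent copy of $\LM(\delta)$. Let $\varepsilon$ and $\eta$ tend to $0$ slowly with $n$.

Finally, let $d\leq5$, and let $\Lambda$ be a small macroscopic cube at the center of $Q$. Lemma \ref{Lglue} remains true, with $c_0/2$, if both walks are required to have $O(n^2)$ steps. Such a walk can be completed into a loop of diameter larger than $\delta$ with $O(n^2)$ steps, by a set of paths of mass $\gtrsim n^{2-d}$. By the Mecke formula, the expected number of pairs of distinct loops of $\LM(\delta)$ in a common cluster is therefore $\gtrsim1$. This number has a bounded second moment, so it is positive with probability $\gtrsim1$.
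\end{proof}

\subsection{The encompass}\label{S53}
The conjecture of \cite{Lup22} uses the following notion of size. The \emph{encompass} $\enc(\wp)$ of a loop is the supremum of the $\varepsilon$ such that $\wp$ is a non-contractible loop in the complement of the closed $\varepsilon$-neighborhood of some affine subspace of codimension $2$. For a cluster, $\widehat\enc(\LC)$ is the supremum of $\enc$ over its closed paths.

A $2\delta$-thin cluster has $\widehat\enc\leq2\delta$. If $\gamma$ is an $\eta$-core of $\LC$, then $\enc(\gamma)\leq\widehat\enc(\LC)\leq\enc(\gamma)+\eta$. The function $\enc$ is continuous for the uniform distance. Also $\mu^{\rm loop}_Q(\enc=\varepsilon)=0$, since otherwise scaling would produce uncountably many atoms. Hence, for $d\geq6$ and $2\delta<\varepsilon$, w.h.p.\ the clusters with $\widehat\enc>\varepsilon$ are exactly the clusters of the loops of $\LM(\delta)\cup\LM'(\delta)$ with $\enc>\varepsilon$.

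\section{The shape of the clusters in dimensions $d>8$}\label{S6}

\subsection{Statement}
Let $\N_x$ be the excursion measure of the Brownian snake, normalized as in \cite{LG99}. Let $\mathcal R$ be the closure of the union of its paths, each stopped when it leaves $Q$. We use the following classical fact; see \cite[Chapters V and VI]{LG99} and \cite[Chapter 10]{Dyn02}. For compact $K\subset\R^d$, the function $w_K(x)=\N_x(\mathcal R\cap K\neq\emptyset)$ is the maximal non-negative solution of $\Delta w=4w^2$ in $Q\setminus K$ that tends to $0$ on $\partial Q\setminus K$.

Given a Brownian loop $\wp$ in $Q$, take a Poisson process of snakes with intensity $4\,dt\,\N_{\wp(t)}$. Let $\LK(\wp)$ be the union of $\wp$ and of their sets $\mathcal R$. It is compact and connected. For $K$ disjoint from $\wp$,
\begin{equation}\label{avoid}
\PP(\LK(\wp)\cap K=\emptyset\mid\wp)=\exp\Big(-4\int w_K(\wp(t))\,dt\Big).
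\end{equation}

\begin{thm}\label{T4}
Let $d>8$ and $\varepsilon>0$. The closures of the rescaled clusters with $\widehat\enc>\varepsilon$ converge in law, for the Hausdorff distance, to the Poisson process
\[
\{\LK(\wp):\ \wp\in\LL^1_Q,\ \enc(\wp)>\varepsilon\},
\]
with independent decorations. Jointly, the loops of $\LL$ with $\enc>\varepsilon$ converge to the family obtained by keeping each of these $\wp$ independently with probability $1/2$. Almost surely the sets $\LK(\wp)$ are pairwise disjoint, have Hausdorff and Minkowski dimension $4$, are polar, and contain no simple loop other than $\wp$.
\end{thm}

This contains the eight assertions of the conjecture in \cite[Section 6]{Lup22}. In the proof we build a target set one vertex at a time. Each increment of the probability to reach the target satisfies a linear equation, by \eqref{dyn}, and these equations add up to $\Delta w=4w^2$.

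\subsection{Decomposition along a path}
We return to the unscaled lattice, with $V_{\rm int}=nQ\cap\Z^d$ and $d\geq9$. Let $K$ be a finite union of closed balls. Enumerate the interior vertices in $nK$ as $y_1,\dots,y_N$, and let $K^j=\{y_1,\dots,y_j\}$. Let $\Omega_s$ be the set of interior vertices at distance at least $sn$ from $nK$. Constants may depend on $K$ and $s$. Set
\[
u_j(x)=\E\big[|\tp(x)|;\ x\lr K^j\big],\qquad v_j=u_j-u_{j-1},\qquad u=u_N .
\]
By \eqref{dyn},
\begin{equation}\label{spine}
v_j(x)=\int\mu^{x,y_j}(d\wp)\,\E[F_j(\wp)],\qquad F_j(\wp)=\frac{\ind_{\wp\nlr K^{j-1}}}{\sqrt{2\ell^{y_j}(\LL)+2\ell^{y_j}(\wp)}} .
\end{equation}
The variable $F_j(\wp)$ is a decreasing function of $\LL$ and depends only on the loops in $\Cl(\wp)$. It can only increase when an initial part of $\wp$ is removed.

For $x\in\Omega_s$ and $A^+\subset\Omega_s$ we have
\begin{equation}\label{apr}
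v_j(x)\lesssim n^{2-d},\qquad\PP(A\lr K^N)\lesssim|A^+|\,n^{-2},\qquad u(x)\lesssim n^{-2}.
\end{equation}
The first two bounds follow from \eqref{hold} and \eqref{arm}. For the third, recall that given $\ell^x(\LL)=t$, the excursions of the loops away from $x$ form a Poisson process of intensity proportional to $t$, independent of the loops avoiding $x$ \cite{LJ11}. So $p(t)=\PP(x\lr K^N\mid\ell^x(\LL)=t)$ is increasing and subadditive. Hence $p(t)\leq(1+t)p(1)\lesssim(1+t)\PP(x\lr K^N)$, and we integrate against $\sqrt{2t}$.

Let $\tau$ be a stopping time at most the exit time of $\Omega_s$. The Markov property in \eqref{spine} gives
\begin{equation}\label{mean}
\E_x[u_l(X_\tau)]-u_l(x)=\sum_{j\leq l}\E_x\int\mu^{X_\tau,y_j}(d\wp)\,\E\big[\ind_{X[0,\tau]\lr K^{j-1}}F_j(\wp)\big].
\end{equation}
This is non-negative, and it is $\lesssim n^{-4}\E_x[\tau]$ by FKG and \eqref{apr}. So on a ball of radius $rn$ in $\Omega_s$, $n^2u_l$ is within $O(r^2)$ of a bounded harmonic function. It follows that the functions $n^2u_l(n\,\cdot)$ are asymptotically equicontinuous on compact subsets of $Q\setminus K$, uniformly in $l$.

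\begin{lemma}\label{Ldec}
Let $A,B$ be fixed finite unions of paths. Let $H\in[0,1]$ depend only on the loops in $\Cl(A)$. Let $F\geq0$ be a decreasing function of $\LL$ that depends only on the loops in $\Cl(B)$. Then
\[
|\E[FH]-\E[F]\,\E[H]|\lesssim\E[F]\sum_{a\in A^+,\,b\in B^+}\|a-b\|^{4-d}.
\]
\end{lemma}

\begin{proof}
Let $\LL'$ be an independent copy of $\LL$. Let $\LL''$ consist of the loops of $\LL$ in $\Cl(B)$ and the loops of $\LL'$ that avoid $\Cl(B)$. It has the law of $\LL$, and $F(\LL'')=F(\LL)$. Also $H(\LL'')=H(\LL')$, unless $\Cl(B)$ meets the set $\Cl'(A)$ built from $\LL'$. This event is increasing in $\LL$, so by FKG the error is at most $\E[F]$ times its probability. By \eqref{two}, this probability is $\lesssim\sum_{a,b}\sum_z\|a-z\|^{2-d}\|z-b\|^{2-d}$.
\end{proof}

\begin{lemma}\label{Lsp}
For $p\in\{2,4\}$ and $x,a\in\Omega_{2s}$,
\[
\sum_j\int\mu^{x,y_j}(d\wp)\,\E[F_j(\wp)]\sum_{b\in\wp^+}\|a-b\|^{p-d}\lesssim n^{-2}\big(\|a-x\|^{p+2-d}+n^{p+5/2-d}\big).
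\]
\end{lemma}

\begin{proof}
It is enough to sum over the vertices $b$ of $\wp$. For $b\in\Omega_s$, remove the part of $\wp$ before its first visit to $b$. The paths through $b$ then have total weight $\lesssim\|x-b\|^{2-d}u(b)$. Summing over $b$ gives the first term. For $b\notin\Omega_s$ we have $|a-b|\geq sn$. So these vertices, on paths with at most $n^{5/2}$ jumps, contribute $\lesssim n^{5/2}n^{p-d}u(x)$. Longer paths in $nQ$ have mass $O(e^{-c\sqrt n})$, and are negligible by \eqref{hold}.
\end{proof}

\subsection{Clusters that meet a random walk}
Let $\nu_l(A)$ be the expected number of clusters that meet both $A$ and $K^l$. Then
\[
\nu_l(A)=\sum_{j\leq l}\PP(A\lr y_j,\ y_j\nlr K^{j-1}),\qquad\PP(A\lr K^l)=\sum_{j\leq l}\PP(A\lr y_j,\ A\nlr K^{j-1}).
\]
By conditioning on the cluster of $y_j$, we get
\begin{equation}\label{first}
\big(1-\PP(A\lr K^N)\big)\,\nu_l(A)\leq\PP(A\lr K^l)\leq\nu_l(A).
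\end{equation}

\begin{lemma}\label{Lrate}
There is $\lambda=\lambda(d)\geq0$ with the following property. Let $\Sigma\subset Q\setminus K$ be compact and let $T=O(n^2)$. Uniformly in $x$,
\[
\E_x\Big[\ind_{X[0,T]\subset n\Sigma}\ \max_l\Big|\nu_l(X[0,T])-\lambda\sum_{i<T}u_l(X_i)\Big|\Big]\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $A_0$ be a fixed finite path starting from $0$, and let $A=x+A_0$ with $x\in n\Sigma$. We show that, uniformly in $x$ and $l$,
\begin{equation}\label{cap}
\nu_l(A)=c(A_0)\,u_l(x)+o(n^{-2}),
\end{equation}
where $0\leq c(A_0)\lesssim|A_0^+|$ does not depend on $K$. Order $A^+$ lexicographically. For a path $\wp$ starting from $z\in A^+$, let
\[
H(\wp)=\frac{\ind\{\Cl(\wp)\text{ meets }A,\text{ and $z$ is its first vertex in }A^+\}}{\sqrt{2\ell^z(\LL)+2\ell^z(\wp)}}\leq(2T_0)^{-1/2}.
\]
By \eqref{dyn}, $\nu_l(A)=\sum_{z\in A^+}\sum_{j\leq l}\int\mu^{z,y_j}(d\wp)\,\E[F_j(\wp)H(\wp)]$. Fix $M<M'$. Write $X[0,M]$ for the first $M$ steps of $\wp$, and $\wp_M$ for the rest. We make three replacements, with constants depending on $A_0$.
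\begin{itemize}
\item Replace $H(\wp)$ by $H_M=H(X[0,M])\wedge M$. The two agree unless $2T_0<M^{-2}$ or $\wp_M\lr A^+$. Use $F_j(\wp)\leq F_j(\wp_M)$, FKG, \eqref{two} and Lemma \ref{Lsp} with $p=2$. The error is $\lesssim n^{-2}(M^{-1}+\E\|X_M-z\|^{4-d}+o(1))$.
\item Replace $F_j(\wp)$ by $F_j(\wp_{M'})$. The two agree unless $X[0,M']\lr K^N$. By FKG and \eqref{apr}, the error is $\lesssim MM'n^{-4}$.
\item Replace $\E[F_j(\wp_{M'})H_M]$ by $\E[F_j(\wp_{M'})]\,\E[H_M]$. By Lemmas \ref{Ldec} and \ref{Lsp}, the error is $\lesssim n^{-2}(\E\|X_{M'}-z\|^{6-d}+o(1))$, with a constant depending on $M$.
\end{itemize}
We are left with $\sum_z\E_z\big[\E[H_M]\,u_l(X_{M'})\big]$, and $u_l(X_{M'})=u_l(x)+o(n^{-2})$ by equicontinuity. Let $n$, then $M'$, then $M$ tend to infinity. By dominated convergence, \eqref{cap} holds with $c(A_0)=\sum_z\E_z\E[H(X[0,\infty))]$, computed in the whole of $\Z^d$.

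\emph{Step 2.} For $a,a'$ within distance $1$ of $n\Sigma$,
\begin{equation}\label{three}
\PP(a\lr a',\ a\lr K^N)\lesssim n^{-2}\big(\|a-a'\|^{4-d}+n^{9/2-d}\big).
\end{equation}
Indeed, by \eqref{dyn} the left-hand side is at most $\sum_j\int\mu^{a,y_j}(d\wp)(2T_0)^{-1/2}\,\E[F_j(\wp_1)\ind_{a'\lr\wp}]$. Apply FKG, \eqref{two}, \eqref{hold} and Lemma \ref{Lsp} with $p=2$.

\emph{Step 3.} Cut $X[0,T]$ into blocks $A_1,A_2,\dots$ of $m$ steps; the remainder is negligible. The difference $\sum_i\nu_l(A_i)-\nu_l(X[0,T])$ is non-negative. It is at most the sum of \eqref{three} over $a\in A_i^+$, $a'\in A_{i'}^+$ and $i<i'$. Since $\E\|X_k-X_0\|^{4-d}\lesssim k^{2-d/2}$ and $d\geq9$, this sum has expectation
\[
\lesssim n^{-2}\,\frac Tm\sum_{k\geq1}k\cdot k^{2-d/2}+n^{13/2-d}\lesssim\frac1m+o(1).
\]
The blocks, translated to the origin, are i.i.d. By \eqref{cap}, equicontinuity and the law of large numbers, $\sum_i\nu_l(A_i)$ is close in $L^1$ to $\lambda_m\sum_{i<T}u_l(X_i)$, uniformly in $l$. Here $\lambda_m=\E_0[c(X[0,m])]/m\lesssim1$. Take for $\lambda$ a limit point of $(\lambda_m)$.
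\end{proof}

\subsection{The semilinear equation}

\begin{prop}\label{Ppde}
Let $f$ be a subsequential limit of $n^2u(n\,\cdot)$, locally uniformly in $Q\setminus K$. Then $d\lambda f\leq4w_K$. If $K\subset Q$, then also $d\lambda f\geq4w_{K'}$ for every compact $K'$ in the interior of $K$.
\end{prop}

\begin{proof}
Use \eqref{mean} with $l=N$. Let $\tau$ be the minimum of $T=\lfloor\varepsilon n^2\rfloor$ and the exit time from a small fixed macroscopic ball around $x$. The event $\{\tau<T\}$ contributes $O(n^{-2}e^{-c/\varepsilon})$. On $\{\tau=T\}$ we replace $X[0,T]$ by $A=X[0,T-n]$, at a cost $O(n^{-3})$ by FKG and \eqref{apr}. We then factorize the expectation. By Lemmas \ref{Ldec} and \ref{Lsp}, the error is
\[
\lesssim n^{-2}\sum_{i\leq T-n}\big(\E\|X_i-X_T\|^{6-d}+n^{13/2-d}\big)\lesssim n^{-2}\big(n^{4-d/2}+n^{17/2-d}\big)=o(n^{-2}).
\]
What remains is $\E_x\big[\ind_{\tau=T}\sum_j\PP(A\lr K^{j-1}\mid X)\,v_j(X_T)\big]$.

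By \eqref{apr}, \eqref{first}, Lemma \ref{Lrate} and equicontinuity, $\PP(A\lr K^{j-1}\mid X)$ equals $\lambda T\,u_{j-1}(X_T)$ up to an error whose maximum over $j$ has mean $o(\varepsilon)$, when $n\to\infty$ and then $\varepsilon\to0$. Moreover, by \eqref{apr},
\[
\sum_ju_{j-1}v_j=\tfrac12u^2-\tfrac12\sum_jv_j^2=\tfrac12u^2+O(n^{-d}).
\]
Let $\beta$ be a standard Brownian motion stopped on leaving the ball. We obtain, locally uniformly in $Q\setminus K$,
\[
\E_x[f(\beta_{\varepsilon/d})]-f(x)=\tfrac12\lambda\varepsilon f(x)^2+o(\varepsilon).
\]
Hence $\Delta f=d\lambda f^2$ weakly, and classically by elliptic regularity. So $w=d\lambda f/4$ solves $\Delta w=4w^2$. By \eqref{mean}, $u$ is subharmonic away from $nK$, and it vanishes on $V_\partial$. With \eqref{apr}, this shows that $f$ tends to $0$ on $\partial Q\setminus K$. By maximality, $w\leq w_K$.

Let now $K\subset Q$, and let $x$ be at a small distance $r$ from $K$. Consider the cube of radius $\lceil2\sqrt d\,rn\rceil$ around the vertex nearest to $nx$. The symmetries of the lattice divide its boundary into $2^dd!$ congruent pieces. The piece in the direction of the nearest ball of $K$ is contained in $nK$. By \eqref{arm}, in $\Z^d$ the center is joined to this piece inside the cube with probability $\gtrsim(rn)^{-2}$. The loops that leave $nQ$ are independent of $\LL$, and visit a given vertex of the cube with probability $O(n^{2-d})$. By \eqref{two}, removing them changes the connection probability by $O(n^{4-d})$. By FKG, $u\gtrsim\PP(\,\cdot\lr K^N)$, so $f(x)\gtrsim r^{-2}$.

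Thus $f$ blows up on $\partial K$. A finite non-negative harmonic function in $Q\setminus K$ cannot do so, hence $\lambda>0$. Since $w_{K'}$ is bounded near $\partial K$ and vanishes on $\partial Q$, the comparison principle gives $w\geq w_{K'}$.
\end{proof}

\subsection{Proof of Theorem \ref{T4}}

\emph{Clusters of independent loops.} Let $\gamma_1,\dots,\gamma_k$ be independent loops in $nQ$, sampled from the normalized measure on loops of diameter larger than $\delta n$, and independent of $\LL$. Let $(\wp_i,\LC_i)_{i\leq k}$ be a subsequential limit in law of the rescaled $(\gamma_i,\overline{\Cl(\gamma_i)})_{i\leq k}$. Take finite unions of balls $K_1,\dots,K_k$, and a further subsequence along which the limits $f_i$ of Proposition \ref{Ppde} exist. We work on the event that each $\wp_i$ avoids $K_i$.

Cut each loop into $q$ arcs of equal duration, and remove short gaps between them. By \eqref{apr}, the gaps change the probability of $\{\gamma_i\nlr nK_i\cap V_{\rm int}\text{ for all }i\}$ by an amount that vanishes with their rescaled duration. The remaining arcs are at macroscopic distance from each other. So by Lemma \ref{Ldec} this probability factorizes over the arcs, up to $O(n^{8-d})$. Each arc has a bounded density with respect to a random walk. By \eqref{first} and Lemma \ref{Lrate}, its factor is asymptotically $1-d\lambda\int_{\rm arc}f_i(\wp_i(t))\,dt+O(q^{-2})$. Hence the conditional probability given the loops converges to $\exp(-d\lambda\sum_i\int f_i(\wp_i(t))\,dt)$.

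This limit lies between the conditional probability that each $\LC_i$ avoids $K_i$ and the conditional probability that each $\LC_i$ avoids the interior $K_i^\circ$. By Proposition \ref{Ppde} and \eqref{avoid}, given the $\wp_i$,
\begin{align*}
\PP(\LC_i\cap K_i^\circ=\emptyset\text{ for all }i)&\geq\textstyle\prod_i\PP(\LK(\wp_i)\cap K_i=\emptyset),\\
\PP(\LC_i\cap K_i=\emptyset\text{ for all }i)&\leq\textstyle\prod_i\PP(\LK(\wp_i)\cap K_i^\circ=\emptyset)\qquad\text{if all }K_i\subset Q.
\end{align*}
In the first line, let the $K_i$ decrease to arbitrary compact sets. In the second, let them increase to $O_i\cap Q$, with $O_i$ open. Since $\LK(\wp_i)$ is the closure of its part in $Q$, it avoids $O_i\cap Q$ only if it avoids $O_i$. Then let the $O_i$ decrease to arbitrary compact sets. We find that the avoidance probabilities agree for all compact sets. They determine the law, so the $\LC_i$ are distributed as independently decorated loops $\LK(\wp_i)$.

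\emph{The point process.} By Corollary \ref{Ckey}(2), w.h.p.\ the sets $\Cl(\gamma_i)$ are disjoint, and so are the clusters of the $\gamma_i$ in $\LL\cup\{\gamma_1,\dots,\gamma_k\}$. Let $\mathfrak m$ be the distribution of $(\wp,\LK(\wp))$ under $\mu_Q^{\rm loop}$ restricted to diameters larger than $\delta$. Consider the loops of $\LM(\delta)$, each marked by the closure of its cluster. By the Mecke formula, the factorial moment measures of this process converge to $(\mathfrak m/2)^{\otimes k}$. So it converges to a Poisson process of intensity $\mathfrak m/2$.

The corresponding process for $\LM(\delta)\cup\LM'(\delta)$ is tight. By Theorem \ref{T3}(4), any limit $\Xi$ has this Poisson process as its thinning by fair coins. So for measurable $0\leq\varphi\leq1$ and $0\leq t\leq1/2$,
\[
\E\prod_{\xi\in\Xi}(1-t\varphi(\xi))=e^{-t\,\mathfrak m(\varphi)}.
\]
Both sides are entire in $t$, as the number of points is Poisson. Taking $t=1$ shows that $\Xi$ is Poisson of intensity $\mathfrak m$. With Section \ref{S53}, this proves the joint convergence.

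\emph{Geometry of the limit.} Let $\mathfrak T$ be the time circle of $\wp$, with the genealogical trees of the snakes grafted on it. These trees are coded by the excursions of a reflected Brownian motion. So $\mathfrak T$ is the image of an interval by a map that is H\"older of every order less than $1/2$, and its upper Minkowski dimension is at most $2$.

Forget for a moment the stopping on $\partial Q$ and the restriction $\wp\subset Q$. Given $\mathfrak T$ and the root of $\wp$, the spatial position is a Gaussian field on $\mathfrak T$ with i.i.d.\ coordinates. Its increments have variance comparable to the distance in $\mathfrak T$. It is therefore H\"older of every order less than $1/2$, and its image has upper Minkowski dimension at most $4$. Cover $\mathfrak T\times\mathfrak T$ by $r^{-4-o(1)}$ products of balls of radius $r$. For two balls at distance bounded from below, the images of the centers are within $r^{1/2-o(1)}$ of each other with probability at most $r^{d/2-o(1)}$. Since $d>8$, the field is a.s.\ injective. The same count shows that two independent copies have disjoint images.

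So $\LK(\wp)$ is homeomorphic to a closed subset of $\mathfrak T$ that contains the circle, and $\wp$ is its only simple loop. It contains the full range of a snake that does not reach $\partial Q$, and this range has Hausdorff dimension $4$ \cite[Chapter IV]{LG99}. Finally, a set of dimension $4<d-2$ is polar. \qed

\end{document}
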